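# Rigidity of the Fukaya categories of products of hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a product of $n$ closed symplectic surfaces of genus at least two. We prove that every equivalence between the split-closed Fukaya categories of two such manifolds is induced by a symplectomorphism, up to tensoring with a derived local system of rank one. Thus the Fukaya category determines $M$, and we obtain its full autoequivalence group in every dimension. We also prove that every homologically essential object with the Floer cohomology of an $n$-torus is a product of simple closed curves carrying such a local system. The starting point is a complete list of the objects for $n=1$.

## 1. Introduction

Let $\Lambda$ be the complex Novikov field, with variable $q$. It is algebraically closed of characteristic zero. All categories are $\Lambda$-linear and $\mathbb Z/2$-graded. Functors are $A_\infty$-functors, taken up to quasi-isomorphism.

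Let $\Sigma$ be a closed connected surface of genus $g\ge2$ with an area form of any total area. Let $\mathcal C(\Sigma)$ be its split-closed derived Fukaya category, as in Auroux–Smith [AS], and let $\Gamma_g$ be its mapping class group. For a product $M=\Sigma_1\times\dots\times\Sigma_n$ of such surfaces, put
$$\mathcal C(M)=\operatorname{Perf}\big(\mathcal C(\Sigma_1)\otimes\dots\otimes\mathcal C(\Sigma_n)\big).$$
By the Künneth theorem [Am, Fu] and the generation criterion [AFOOO], this is the split-closed derived Fukaya category of $M$. We take the formula as the definition, so all Floer theory below takes place on surfaces.

### Previous results

We ask which objects and which equivalences come from geometry. For $n=1$ the following is known.

- Auroux and Smith [AS] proved that a spherical object with non-zero Chern character is a simple closed curve with a rank one local system. They deduced a surjection $\operatorname{Auteq}\mathcal C(\Sigma)\to\Gamma_g$ and conjectured its kernel.
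- Pascaleff and Sibilla [PS, Cor. 6.18] proved that every object is represented by immersed curves with brane data. This answered a question of Haiden, Katzarkov and Kontsevich [HKK].
- Wu and Zhang [WZ] proved the Auroux–Smith conjecture: $\operatorname{Auteq}\mathcal C(\Sigma)=(H^1(\Sigma;\Lambda^*)\rtimes\Gamma_g)\times\mathbb Z/2$.

For closed manifolds of higher dimension, the comparable results that I know concern Calabi–Yau manifolds, such as the four-torus [AbS] and certain K3 surfaces [SS]. They are imported from algebraic geometry by mirror symmetry. I know of no such results for $\mathcal C(M)$ with $n\ge2$.

### Main results

Define
$$\operatorname{Pic}(M)=\mathbb Z/2\times H^1(M;\Lambda^*)\times\bigoplus_{k\ge1}H^{2k+1}(M;\Lambda).$$
In §4 we construct a faithful action of this group on $\mathcal C(M)$. The first factor is the shift. The second acts by flat line bundles and flux. A class $\alpha$ in the third acts by tensoring with a derived local system $V_\alpha$, the trivial line bundle with superconnection $d+\alpha$.

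**Theorem A.** *Let $M$ and $M'$ be products of closed symplectic surfaces of genus at least two. Every equivalence $\mathcal C(M)\to\mathcal C(M')$ is the composite of an element of $\operatorname{Pic}(M)$ and a symplectomorphism $M\to M'$ that maps factors to factors. In particular, $\mathcal C(M)$ determines $M$ up to symplectomorphism, and*
$$\operatorname{Auteq}\mathcal C(M)\cong\operatorname{Pic}(M)\rtimes\big((\Gamma_{g_1}\times\dots\times\Gamma_{g_n})\rtimes\mathfrak S\big),$$
*where $\mathfrak S$ is the group of permutations of the factors that preserve genus and area.*

So the literal analogue of the Auroux–Smith conjecture fails for every $n\ge2$, and $H^3\oplus H^5\oplus\cdots$ is exactly the correction needed.

Call $X\in\mathcal C(M)$ *torus-like* if $\operatorname{End}^*(X)$ is an exterior algebra on $n$ odd generators. Call $X$ *essential* if the closed–open map $\kappa_X:H^*(M;\Lambda)\to\operatorname{End}^*(X)$ is non-zero on $H^n(M;\Lambda)$. For an embedded Lagrangian bounding no holomorphic discs, this says that its homology class is non-zero.

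**Theorem B.**

1. *The essential torus-like objects of $\mathcal C(M)$ are exactly the objects $(S_1\boxtimes\dots\boxtimes S_n)\otimes V_\alpha$, where each $S_i$ is a non-separating simple closed curve in $\Sigma_i$ with a rank one local system.*
2. *If $n\le2$, every torus-like object, essential or not, is a product of objects $B(\gamma_i,\lambda_i,1)$ from Theorem C with each $\gamma_i$ simple.*

Theorems A and B are new for all $n\ge2$. Their proofs need the following precise form of the Pascaleff–Sibilla theorem, including uniqueness. We give an independent proof.

Fix a hyperbolic metric on $\Sigma$. For primitive closed geodesics $\gamma,\gamma'$, let $i(\gamma,\gamma')$ be the number of $\pi_1$-orbits of ordered pairs consisting of a lift of $\gamma$ and a lift of $\gamma'$ that cross. Write $\bar\gamma$ for $\gamma$ with its orientation reversed.

**Theorem C.** *The indecomposable objects of $\mathcal C(\Sigma)$ are in bijection with triples $(\gamma,\lambda,r)$, where $\gamma$ is an oriented primitive closed geodesic, $\lambda\in\Lambda^*$ and $r\ge1$. The object $B(\gamma,\lambda,r)$ is an immersed curve homotopic to $\gamma$ with a local system of rank $r$. Its shift is $B(\bar\gamma,\lambda^{-1},r)$, and*
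$$\dim\operatorname{Hom}^*\big(B(\gamma,\lambda,r),B(\gamma',\lambda',r')\big)=rr'\,i(\gamma,\gamma')+2\delta\min(r,r'),\tag{1}$$
*where $\delta=1$ if $(\gamma',\lambda')$ is $(\gamma,\lambda)$ or $(\bar\gamma,\lambda^{-1})$, and $\delta=0$ otherwise.*

In particular, the spherical objects are exactly the $B(\gamma,\lambda,1)$ with $\gamma$ simple.

### Method

For Theorem C we compute a cone on an auxiliary open surface immersed in $\Sigma$. We transfer only the *dimensions* of Floer groups back to $\Sigma$. Auslander–Reiten theory shows that this suffices.

For products, the key observation is that $\mathcal C(\Sigma)$ is split-generated by separating curves. This makes $\mathcal C(M)$ the category of perfect modules over an algebra graded by $H_1(M;\mathbb Z)$, so local systems act algebraically. An essential torus-like object has a large stabiliser for this action, and therefore lifts along towers of double covers. High enough in such a tower, the curves that Theorem C attaches to the object have no crossings. This gives Theorem B, from which we deduce Theorem A.

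Several ideas are borrowed. Lifting objects to covers comes from [AS]. Passing from infinitesimal to actual invariance follows Seidel [Se2] and Rouquier [Ro]. The last step of Theorem A, which reduces to a chain of curves and takes the logarithm of an $A_\infty$-automorphism, adapts [WZ] and [Op].

## 2. Curves on a surface

We write $\operatorname{thick}(X)$ for the subcategory split-generated by $X$. The categories $\mathcal C(M)$ are Hom-finite and idempotent complete, so the Krull–Schmidt theorem holds in them.

A *curve* is an oriented, homotopically non-trivial immersed circle whose lifts to the universal cover are embedded. This is the unobstructedness condition of [AS, Lemma 2.2]. A *brane* is a curve with a unitary local system of finite rank. We fix the spin structures, since changing one only twists the local system.

Morphisms are defined using Hamiltonian perturbations, so curves need not be self-transverse. For mutually transverse curves, the differential and product count immersed bigons and triangles, weighted by area and holonomy.

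We use the following known facts.

**(F1)** $\mathcal C(\Sigma)$ is smooth and proper. It is split-generated by a *chain* $\zeta_1,\dots,\zeta_{2g}$ of simple closed curves, in which consecutive curves meet once and other pairs are disjoint. The closed–open map $H^*(\Sigma;\Lambda)\to HH^*(\mathcal C(\Sigma))$ is a ring isomorphism [AS, 2.15, 2.16, 2.18].

**(F2)** Composition followed by a trace is a perfect pairing $\operatorname{Hom}^*(X,Y)\otimes\operatorname{Hom}^{1-*}(Y,X)\to\Lambda$ on $\mathcal C(\Sigma)$. This is Poincaré duality [Se1, AFOOO].

**(F3)** In the completion of a compact surface with non-empty boundary, every twisted complex of branes is isomorphic to a direct sum of branes. This is the theorem of [HKK], in the form [AS, Thm. 4.2]. Arcs do not occur, because non-zero arcs have infinite-dimensional wrapped endomorphisms.

**(F4)** Let $p:\Sigma'\to\Sigma$ be a connected double cover with character $\chi$, and pull back the area form. Then $\mathcal C(\Sigma')$ is the equivariant category for the action of $\mathbb Z/2$ on $\mathcal C(\Sigma)$ by tensoring with $\chi$, and $p_*$ is the forgetful functor [AS, §6.2].

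**(F5)** Applying $q\,d/dq$ to the structure constants of an $A_\infty$-category defines its Kodaira–Spencer class in $HH^{\mathrm{even}}$. This class is Morita invariant and additive under tensor products. For $\mathcal C(\Sigma)$ it is the closed–open image of $[\omega]$, since $q\,d/dq$ weights each polygon by its area [GPS, Sh].

If a curve $c$ is homotopic to a geodesic $\gamma$, the signed area $s$ swept by a homotopy is well defined. Call $s$ the *flux* of $c$. The *monodromy* of a brane $(c,\xi)$ is $q^s\operatorname{hol}(\xi)$. Let $B(\gamma,\lambda,r)$ be a brane in the primitive class $\gamma$ whose monodromy is a Jordan block of size $r$ and eigenvalue $\lambda$. It exists because every flux can be realised [AS, 2.8, 2.9].

**Lemma 2.1.** *The brane $B(\gamma,\lambda,r)$ is unique up to isomorphism, every brane is a direct sum of such branes, and (1) holds. The same is true in the completion of a compact surface with boundary.*

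*Proof.* Polygons lift to the universal cover. So the Floer complex of two branes splits into *sectors*, one for each $\pi_1$-orbit of pairs $(\ell,\ell')$ of lifts. Each component of a product lies in a sector $(\ell_0,\ell_2)$, where $(\ell_0,\ell_1)$ and $(\ell_1,\ell_2)$ represent the input sectors.

Suppose $\ell$ and $\ell'$ have different axes. Then their four endpoints at infinity are distinct. The sector is the Floer complex of two embedded lines in a plane that meet finitely often, and its weights can be removed by a change of basis. Removing bigons shows that its cohomology vanishes unless the axes cross. If they cross, it has dimension $rr'$ and lies in a single parity.

Suppose the curves are primitive and the axes agree. There is one such sector. It is the Floer complex of two embedded circles in the annular cover, which is a cylinder with two ends of infinite area. If the signed area between the circles is non-zero, they are displaceable from each other. Otherwise they are Hamiltonian isotopic, and the cohomology is $H^*(S^1;\operatorname{Hom}(\xi,\xi'))$ up to shift. This proves (1).

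Isomorphisms in an annular cover push forward to isomorphisms on the surface, which gives uniqueness. In the same way, a brane in the class $\gamma^m$ is isomorphic to one running $m$ times around a primitive curve. That is the primitive curve with the direct image local system. Now take the Jordan normal form. ∎

Reversing the orientation shifts a brane, so $B(\gamma,\lambda,r)[1]\cong B(\bar\gamma,\lambda^{-1},r)$.

## 3. Proof of Theorem C

Call an object *geodesic* if it is a finite direct sum of objects $B(\gamma,\lambda,r)$. Put $h_Z(Y)=\dim\operatorname{Hom}^*(Y,Z)$.

**Lemma 3.1.** *The objects $B(\gamma,\lambda,r)$ are indecomposable and pairwise non-isomorphic. If $Z'$ is geodesic and $h_Z=h_{Z'}$ on every $B(\gamma,\lambda,r)$, then $Z$ is geodesic.*

*Proof.* Fix $\gamma$ and $\lambda$. Write $B_r=B(\gamma,\lambda,r)$ and $B_0=0$. Then
$$\operatorname{End}^*(B_r)=R\oplus R\theta\oplus I,$$
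where $R=\Lambda[t]/t^r$, the class $\theta$ generates $H^1(S^1)$, and $I$ is the sum of the crossing sectors.

We claim that the even part $I^0$ is a nilpotent ideal of $\operatorname{End}^0(B_r)$. Orient the circle at infinity so that a crossing sector $(\ell,\ell')$ is even exactly when the endpoints have cyclic order $\ell_-,\ell'_-,\ell_+,\ell'_+$. Normalise these points to $0,x,\infty,-y$ with $x,y>0$, and call $x/y$ the slope of the sector.

Suppose a product of even crossing classes, in sectors $(\ell_0,\ell_1)$ and $(\ell_1,\ell_2)$, has a non-zero component in $(\ell_0,\ell_2)$. Then $\ell_2\ne\ell_0$, because $(\ell_1,\ell_0)$ is odd. So all three pairs are even crossings. Normalising with respect to $\ell_0$, this forces $x_2>x_1$ and $y_2<y_1$, so the slope strictly increases. There are finitely many slopes, and multiplication by $R$ preserves sectors. This proves the claim, and so $\operatorname{End}^0(B_r)$ is local.

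The almost split sequence of Jordan blocks gives an exact triangle
$$B_r\to B_{r-1}\oplus B_{r+1}\to B_r\xrightarrow{\,w\,}B_r[1],$$
where $w$ is a non-zero multiple of $t^{r-1}\theta$. Multiplication by $w$ preserves sectors and changes parity, so $Iw=0$. Hence a homogeneous endomorphism $e$ satisfies $ew\ne0$ exactly when it is even and invertible. In particular $B_r\not\cong B_r[1]$.

Let $Z$ be indecomposable, and let $f\in\operatorname{Hom}^*(B_r,Z)$ be homogeneous with $fw\ne0$. By (F2) there is a homogeneous $f'$ with $f'fw\neq0$. So $f'f$ is invertible, and $Z$ is $B_r$ or $B_r[1]$. For these two objects, composition with $w$ has rank one. The long exact sequence now shows that, for every $Z$,
$$h_Z(B_r)-\tfrac12\big(h_Z(B_{r-1})+h_Z(B_{r+1})\big)\tag{2}$$
is the total multiplicity of $B_r$ and $B_r[1]$ in $Z$. Together with (1), this shows that distinct triples give non-isomorphic objects.

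For the last statement, write $Z=Z_0\oplus Z_1$, where $Z_0$ collects the geodesic summands. By (2), $Z_0$ agrees with $Z'$ up to shifts of summands. Hence $h_{Z_1}$ vanishes on all branes, and $Z_1=0$. ∎

**Proposition 3.2.** *Let $S$ be a rank one brane on a non-separating simple closed curve, let $X$ be geodesic, and let $f:S\to X$ be a morphism. Then $C=\operatorname{Cone}(f)$ is geodesic.*

*Proof.* Write $S=B(\sigma,\lambda_0,1)$. Summands of $X$ orthogonal to $S$ split off the cone. So we may assume that each summand either crosses $\sigma$ or is $B(\sigma,\lambda_0,r)$ up to shift.

*Step 1: standard curves.* Choose a collar $K=[-1,1]\times S^1$ of $S$. Give the closure $\Sigma_0$ of its complement a hyperbolic metric with geodesic boundary. In the universal cover, call the lifts of $K$ *walls* and the lifts of $\Sigma_0$ *chambers*. They are the edges and vertices of a tree. Two walls of a chamber are joined by a unique common perpendicular. Call these segments, and their images in $\Sigma_0$, *orthogeodesics*.

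Call a curve *standard* if it is of one of two kinds:

- a graph over $S^1$ in $K$;
- a curve that alternates between orthogeodesics and arcs in $K$ which are graphs over $[-1,1]$.

A lift of a curve of the second kind follows a line in the tree, so it is embedded. Every class that crosses $\sigma$ contains such a curve, and by changing the graphs we can give it any flux. So we may represent $X$ by standard curves transverse to $S$.

*Step 2: an open surface.* Form an abstract surface $N$ by attaching to $K$ one thin band for each distinct orthogeodesic used by $X$. It has an obvious immersion $j:N\to\Sigma$, and we pull back the area form. The branes $S$ and $X$ lift to $N$.

Let $c$ be a standard curve in $N$, and let $\ell$ be a lift of $j(c)$ to $\widetilde\Sigma$. Let $W(\ell)\subset\widetilde\Sigma$ be the union of the walls and lifted bands along which $\ell$ runs. It is a contractible subsurface with a canonical map to $N$. An immersed polygon with boundary in $W(\ell)$ has degree zero over every point outside $W(\ell)$. Therefore:

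$(*)$ *An immersed polygon with boundary in $W(\ell)$ lies in $W(\ell)$, and so lifts to $N$.*

In particular, $CF(S,X)$ is the same complex in $N$ and in $\Sigma$. So $f$ can be regarded as a morphism in $N$.

*Step 3: the cone in $N$.* By (F3) and Lemma 2.1, the cone of $f$ in the completion of $N$ is a direct sum $X'$ of primitive branes. We show that they can be taken standard.

For $\mu\ne\lambda_0$, the brane $B(\sigma,\mu,1)$ is orthogonal to $S$. So its Floer cohomologies with $X$ and with $X'$ agree. By (1), every summand of $X'$ parallel to $\sigma$ is some $B(\sigma,\lambda_0,r)$ up to shift. Also, the sum $\sum r\,i_N(c,\sigma)$ over summands, with curve $c$ and rank $r$, is the same for $X$ and $X'$.

Let $b(c)$ be the number of bands traversed by a cyclically reduced representative of $c$. The cocores of the bands are disjoint from $S$. Taking Floer cohomology with them shows that $\sum r\,b(c)$ is also the same for $X$ and $X'$.

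Between consecutive bands, $c$ either crosses $K$ or returns to the same side. So $i_N(c,\sigma)\le b(c)$, with equality exactly when $c$ always crosses. Equality holds for all summands of $X$, hence for all summands of $X'$. By Lemma 2.1, we may therefore represent $X'$ by standard curves in $N$.

These curves remain primitive in $\Sigma$. Indeed, a root of $j(c)$ preserves the corresponding line in the tree. So it preserves $W(\ell)$ and its map to $N$, and gives a root of $c$. Thus $jX'$ is a geodesic object whose summands are the images of those of $X'$.

The curves of $S$, $X$ and $X'$ lie in the union of $K$ and the cores of the bands. So the isomorphism $\operatorname{Cone}(f)\cong X'$ in $N$ persists when the bands are made thinner.

*Step 4: comparison.* By Lemma 3.1, it suffices to prove $h_C(Y)=h_{jX'}(Y)$ for all $Y=B(\gamma,\mu,r)$.

Suppose $i(\gamma,\sigma)=0$ and $Y$ is not $B(\sigma,\lambda_0,r)$ up to shift. Then $h_C(Y)=h_X(Y)$. By (1), neither $h_X(Y)$ nor $h_{jX'}(Y)$ depends on $\mu$ in this range, so we are free to change the flux of $Y$. In all cases, then, we may assume that $Y$ is a standard curve or a closed geodesic in the interior of $\Sigma_0$.

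Make the bands thin, depending on $Y$, and perturb $Y$ slightly into general position. We claim that each lift $\tilde Y$ meets each $W(\ell)$ in a connected set. This is clear if either lies in a single wall. Otherwise there are two cases.

- Suppose they share no wall. Then they share at most one chamber. There two distinct geodesics meet at most once, so $\tilde Y$ meets the band in at most one segment.
- Suppose they share walls. These are consecutive, and between them $\tilde Y$ runs in the bands of $W(\ell)$. In the chamber at either end of this run, $\tilde Y$ and $\ell$ follow distinct perpendiculars to the same boundary geodesic. These are disjoint, and afterwards the paths diverge in the tree.

Only finitely many configurations of nearby segments occur modulo $\pi_1\Sigma$, so one choice of thickness works for all lifts.

The fibre product $j^{-1}Y$ is a finite union of unobstructed arcs and curves in $N$. For $Z=S,X,X'$, the complexes $CF_\Sigma(Y,jZ)$ and $CF_N(j^{-1}Y,Z)$ have the same generators. By the claim and $(*)$, they count the same bigons.

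The same holds for triangles with sides on $Y$, $S$ and $X$. If the $X$-side lies on $\ell$, then the $S$-side lies in a wall of $W(\ell)$, and the $Y$-side lies in $W(\ell)$ by the claim. So multiplication by $f$ is the same on both surfaces, and
$$h_C(Y)=\dim HF_N(j^{-1}Y,\operatorname{Cone}f)=\dim HF_N(j^{-1}Y,X')=h_{jX'}(Y).\qquad∎$$

By induction on length, Proposition 3.2 shows that every twisted complex of chain curves is geodesic. By (F1), every object is a summand of such a complex, so it is geodesic by Krull–Schmidt. With Lemmas 2.1 and 3.1, this proves Theorem C. ∎

## 4. The action of local systems

### 4.1. A graded generator

For each chain curve $\zeta$, choose a separating simple closed curve $\sigma$ with $i(\sigma,\zeta)>0$. Seidel's exact triangle for the Dehn twist [Se1],
$$\operatorname{Hom}^*(\zeta,\sigma)\otimes\zeta\to\sigma\to\tau_\zeta\sigma,$$
shows that $\zeta\in\operatorname{thick}(\sigma\oplus\tau_\zeta\sigma)$. So finitely many separating curves split-generate $\mathcal C(\Sigma)$.

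Choose lifts of these curves to the universal abelian cover. Each Floer generator joins a chosen lift to the translate of a chosen lift by some $h\in H_1(\Sigma;\mathbb Z)$. Call $h$ its *weight*. Polygons lift, so all operations preserve total weight. Passing to quasi-isomorphic dg algebras, we obtain
$$\mathcal C(\Sigma_i)=\operatorname{Perf}A_i,\qquad\mathcal C(M)=\operatorname{Perf}A,\qquad A=A_1\otimes\dots\otimes A_n,$$
where $A$ is graded by $H=H_1(M;\mathbb Z)$. Since $A$ is smooth and proper, the perfect modules are those with finite-dimensional cohomology. By (F1) and the Künneth formula, $HH^*(A)=H^*(M;\Lambda)$.

Let $X$ be a dg $A$-module and $V$ a dg $\Lambda[H]$-module. Make $X\otimes V$ an $A$-module by letting an element $b$ of weight $h$ act as $b\otimes h$. This operation is exact, and $(X\otimes V)\otimes V'=X\otimes(V\otimes V')$.

If $V$ is a unitary local system, this is the geometric functor of tensoring branes with $V$. Indeed, the chosen lifts trivialise $V$ along the generators, and the holonomy along one side of a polygon equals the holonomy along the remaining sides.

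In particular, the algebraic torus $T=H^1(M;\Lambda^*)=\prod T_i$ acts, where $T_i=H^1(\Sigma_i;\Lambda^*)$. We write the action as $X\mapsto X_z$. On one surface,
$$B(\gamma,\lambda,r)_z\cong B(\gamma,z(\gamma)\lambda,r).\tag{3}$$
For unitary $z$ we have just seen this. For $z=q^a$ with $a$ real, it is Fukaya's trick [AS, §3.3]: moving a brane by a small symplectic isotopy of flux $a$ changes the area of each polygon by the integral of $a$ along the corresponding side, up to rescaling generators. This has the same effect on its Yoneda module as tensoring with $q^a$. Larger isotopies are handled by subdivision.

### 4.2. Derived local systems of rank one

Write $H^1=H^1(M;\Lambda)$. Let $\Omega$ be the polynomial de Rham complex of the affine space $H\otimes\Lambda$, with $H$ acting by translations. It resolves the trivial module $\Lambda$, and its invariant forms are $\wedge^*H^1=\operatorname{Ext}^*_{\Lambda[H]}(\Lambda,\Lambda)$. These forms act on the functor $-\otimes\Omega\simeq\mathrm{id}$, which gives a ring map
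$$\kappa:\wedge^*H^1\to HH^*(A)=H^*(M;\Lambda).$$

For an integral class $a\in H^1(\Sigma_i)$, the element $\kappa(a)$ is the extension class of the unipotent rank two local system defined by $a$. So it restricts to $a|_\gamma$ on each simple closed curve $\gamma$, up to an overall sign convention. By (F1), these restrictions determine an odd Hochschild class. Hence $\kappa$ is the cup product map, which is surjective. We write $\kappa_X$ also for its composite with the map to $\operatorname{End}^*(X)$.

Put $U=\bigoplus_{k\ge1}\wedge^{2k+1}H^1$ and $P=T\times U$. This is a commutative algebraic group with Lie algebra $\wedge^{\mathrm{odd}}H^1$. For a commutative $\Lambda$-algebra $R$ and $u=(z,\alpha)\in P(R)$, let
$$V_u=(\Omega\otimes R,\ d+\alpha\wedge),$$
with the action of $H$ twisted by $z$. We write $V_\alpha$ when $z=1$, and $X_u=X\otimes V_u$.

We have $\alpha=d\beta$ for a nilpotent even form $\beta$. Conjugation by $e^\beta$ shows that $V_u\simeq R$ as a complex of $R$-modules, and that the wedge product $V_u\otimes_RV_{u'}\to V_{uu'}$ is a quasi-isomorphism.

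The first-order deformation of $X$ in a direction $v\in\wedge^{\mathrm{odd}}H^1$ has class $\kappa_X(v)$. For $v\in U$ this is immediate. For $v\in H^1$, multiply by the function $1+\epsilon v$ on $H\otimes\Lambda$; this turns the twist of the $H$-action into the differential $d+\epsilon v$.

### 4.3. Stabilisers

Let $E$ be a smooth and proper dg algebra and $Q$ a commutative affine algebraic group. By an *action* of $Q$ we mean $R$-linear exact functors $X\mapsto X_u$, for $u\in Q(R)$, on the $E\otimes R$-modules that are perfect over $R$. They must be compatible with base change and satisfy $X_1\cong X$ and $(X_u)_{u'}\cong X_{uu'}$. Thus $P$ acts on $A$-modules. It also acts on bimodules, by composition of functors on either side.

**Lemma 4.1.** *For $X\in\operatorname{Perf}E$, the stabiliser $G=\{u: X_u\cong X\}$ is a closed subgroup of $Q$. Its Lie algebra is the kernel of the deformation class map $\operatorname{Lie}Q\to\operatorname{End}^1(X)$.*

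*Proof.* Let $\mathcal X$ be the universal family over $Q$. Both $\mathcal X$ and $\mathcal E=\hom_E(X,\mathcal X)$ are perfect over $\mathcal O(Q)$. Stratify $Q$ so that both have locally free cohomology on each stratum. Over a stratum, the isomorphisms $X\to X_u$ form an open subset of a vector bundle. So $G$ is constructible, and its description is compatible with field extensions. A constructible subgroup is closed.

Near a general point of $G$, a local section of that open subset trivialises $\mathcal X|_G$. By translation, $\mathcal X|_G$ is trivial near the identity. So $\operatorname{Lie}G$ lies in the kernel.

Conversely, let $v$ have zero deformation class, so that $\exp(\epsilon v)$ fixes $X$ over $\Lambda[\epsilon]/\epsilon^2$. Put $R_m=\Lambda[\epsilon_1,\dots,\epsilon_m]/(\epsilon_i^2)$ and $t=\sum\epsilon_i$. By the group law, $\exp(tv)$ fixes $X$ over $R_m$.

The subring $\Lambda[t]/t^{m+1}$ of symmetric elements is a direct summand of $R_m$, by averaging. So $\mathrm{id}_X$ lifts to a morphism $X\to X_{\exp(tv)}$ modulo $t^{m+1}$, for every $m$. Since $\mathcal E$ is perfect, it lifts over $\Lambda[[t]]$. The lift is an isomorphism by Nakayama's lemma. Thus $\exp(tv)$ is a $\Lambda((t))$-point of $G$, and $v\in\operatorname{Lie}G$. ∎

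By the Jordan decomposition, every closed subgroup $G\subset P$ satisfies
$$G=(G\cap T)\times(G\cap U).\tag{4}$$

Apply this to the stabiliser of the identity bimodule. By (3), $T$ acts faithfully. By Lemma 4.1, the kernel of the action of $U$ is $\ker(U\to H^*(M;\Lambda))$. The connected group $P$ preserves the Euler characteristic of $\operatorname{Hom}^*(Y,-)$ for each $Y$, so its image does not contain the shift. We obtain a faithful action of $\operatorname{Pic}(M)$.

## 5. Proof of Theorem B

Let $X$ be torus-like, and let $\mathfrak m$ be the maximal ideal of $\operatorname{End}^*(X)$. A product of $n$ elements of $\mathfrak m$ is non-zero exactly when they generate the algebra. So $X$ is essential exactly when $\kappa_X$ is surjective. This property is preserved by equivalences. Hence all the objects listed in Theorem B(1) are essential and torus-like.

**Lemma 5.1.** *If $X$ is essential and torus-like, then $\dim\kappa_X(H^1(\Sigma_i))\le1$ for each $i$.*

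*Proof.* By Lemma 4.1 and (4), $\kappa_X(H^1)\cap\kappa_X(U)=0$. Since $\kappa_X$ is surjective, $\kappa_X(U)$ is the odd part of $\mathfrak m^2$. So $\kappa_X(H^1)$ injects into $\mathfrak m/\mathfrak m^2$.

Let $k$ be the rank of $H^1(\Sigma_i)\to\mathfrak m/\mathfrak m^2$. The induced map $\wedge^2H^1(\Sigma_i)\to\mathfrak m^2/\mathfrak m^3$ has rank $\binom k2$, and it factors through the cup product to $H^2(\Sigma_i)=\Lambda$. If $k\ge2$, then $k=2$ and the cup product is pulled back from a two-dimensional quotient. This is impossible, since the cup product is non-degenerate and $g_i\ge2$. ∎

By a *product torus* we mean an object $L=S_1\boxtimes\dots\boxtimes S_n$, where $S_i=B(\gamma_i,\lambda_i,1)$ and each $\gamma_i$ is simple.

**Lemma 5.2.** *Let $L$ be a product torus, and let $X\in\operatorname{thick}(L)$ be essential and torus-like. Then each $\gamma_i$ is non-separating and $\operatorname{thick}(X)=\operatorname{thick}(L)$. Choose $a_i\in H^1(\Sigma_i;\mathbb Z)$ with $a_i(\gamma_i)=1$. Then, up to shift, $X\cong L\otimes V_\alpha$ for some $\alpha\in U\cap\wedge(a_1,\dots,a_n)$.*

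*Proof.* Tensoring with a unitary line bundle that is trivial on all the $\gamma_i$ restricts to the identity functor of $\operatorname{thick}(L)$. Such characters are Zariski dense in $\{z:z(\gamma_i)=1\text{ for all }i\}$. By Lemma 4.1, $\kappa_X$ kills every class in $H^1$ that vanishes on all the $\gamma_i$.

Since $\kappa_X$ is surjective, each $\gamma_i$ is therefore non-separating, and $\kappa_X$ maps $\wedge(a_1,\dots,a_n)$ isomorphically onto $\operatorname{End}^*(X)$. The same holds for $\kappa_L$.

Let $\mathcal D$ be the thick subcategory generated by $\Lambda$ in the derived category of $\Lambda[\mathbb Z^n]=\Lambda[t_1^{\pm1},\dots,t_n^{\pm1}]$. Up to quasi-isomorphism, its objects are the dg modules with finite-dimensional cohomology on which the $t_i-1$ act locally nilpotently. It is closed under duals and tensor products over $\Lambda$.

Regard these as $H$-modules through $(a_i):H\to\mathbb Z^n$. The functor $V\mapsto L\otimes V$ is an isomorphism on the endomorphisms of the generator, so it is an equivalence $\mathcal D\to\operatorname{thick}(L)$. Write $X=L\otimes V$. The statement about $\kappa_X$ says that the unit $\Lambda\to V^\vee\otimes V$ induces an isomorphism on $\operatorname{Hom}^*(\Lambda,-)$. So the unit is an isomorphism. Hence $H^*(V)$ is one-dimensional, and $L\cong X\otimes V^\vee\in\operatorname{thick}(X)$.

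It remains to identify $V$. After a shift, $H^*(V)$ is even. Let $\Omega_n$ be the polynomial de Rham complex for $\mathbb Z^n$. Evaluation at the origin identifies $(V\otimes\Omega_n)^{\mathbb Z^n}$ with $V\otimes\wedge(a_1,\dots,a_n)$, with differential $D=d_V+\sum a_i\log t_i$.

Apply homological perturbation to a contraction of $V$ onto $H^*(V)$. The series is finite, because the $a_i$ generate a nilpotent ideal. It produces a free rank one module over the exterior algebra. Its generator gives an element $s$ with $Ds=\alpha s$, whose constant term generates $H^*(V)$. Here $\alpha$ is odd, and it has no linear term because each $\log t_i$ acts by zero on $H^*(V)$. So $s$ defines a quasi-isomorphism $\Lambda\to V\otimes V_{-\alpha}$, and $V\cong V_\alpha$. ∎

For $X\in\mathcal C(M)$, let $X|_i\in\mathcal C(\Sigma_i)$ be its restriction along $A_i\to A$. The subcategory $\operatorname{thick}(X|_i)$ does not depend on the generators chosen in the other factors.

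**Lemma 5.3.**

1. *If $X|_i\in\operatorname{thick}(Z_i)$ for all $i$, then $X\in\operatorname{thick}(Z_1\boxtimes\dots\boxtimes Z_n)$.*
2. *If $X$ is indecomposable, then $X|_i$ is not a direct sum of two non-zero mutually orthogonal objects.*

*Proof.* For a perfect module $Z$, put $F_Z=\hom(Z,-)\otimes^{\mathbb L}_{\operatorname{end}(Z)}Z$. The counit $F_Z\to\mathrm{id}$ is an isomorphism on $\operatorname{thick}(Z)$, and $F_Z$ kills objects orthogonal to $Z$. For $Z\in\mathcal C(\Sigma_i)$, the functor $F_Z$ is given by an $A_i$-bimodule. So it acts on $A$-modules and commutes with restriction to $A_i$. Restriction detects quasi-isomorphisms.

In (1), it follows that $X\cong F_{Z_1}\cdots F_{Z_n}X=F_{Z_1\boxtimes\dots\boxtimes Z_n}X$. So $X$ lies in the localising subcategory generated by the product. Being compact, it lies in the thick subcategory [Ne].

In (2), an orthogonal splitting $X|_i=Z\oplus Z'$ would give $X\cong F_ZX\oplus F_{Z'}X$ with both summands non-zero. ∎

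### Lifting to covers

Let $p:M'\to M$ be a connected double cover of one factor, with character $\chi$ and deck involution $\tau$. By (F4), $\mathcal C(M')=\operatorname{Perf}(A\rtimes\mathbb Z/2)$. Consequently
$$\operatorname{End}^*(p_*X')=\operatorname{End}^*(X')\oplus\operatorname{Hom}^*(X',\tau X').\tag{5}$$
The projection formula for unipotent local systems gives $p_*\circ\kappa_{X'}\circ p^*=\kappa_{p_*X'}$. In the covered factor, $(p_*X')|_i=p_*(X'|_i)$. In the other factors, the restrictions of $X'$ and of $p_*X'$ generate the same thick subcategory.

If $X$ is indecomposable and $X_\chi\cong X$, then $X\cong p_*X'$ for some $X'$. To see this, take an isomorphism $f:X\to X_\chi$ and put $e=f_\chi f$. Choose an inverse square root $e^{-1/2}$ that is a polynomial in $e$. Since $fe=e_\chi f$, the map $fe^{-1/2}$ is an equivariant structure on the level of cohomology. In characteristic zero it can be made strict [AS, Lemma 6.1].

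A *lift* of $X$ is an object $X'$ with $p_*X'\cong X$, where $p$ is any finite composite of such double covers. Lifts of indecomposable objects are indecomposable.

**Proposition 5.4.** *Let $X$ be indecomposable. Suppose $\dim\kappa_{X'}(H^1(\Sigma'_i))\le1$ for every lift $X'$ and every $i$. Then some lift lies in $\operatorname{thick}(L')$ for a product torus $L'$.*

*Proof.* By Lemma 5.3(1), it suffices to treat one factor at a time. We find a lift, covering only $\Sigma_i$, such that $X'|_i$ lies in the thick subcategory of a spherical object.

Put $\pi=\pi_1\Sigma_i$. By Theorem C, $X|_i$ is a direct sum of branes; let $r$ be their total rank. Consider pairs $(x,y)$ of primitive elements of $\pi$ whose axes cross and whose classes occur in $X|_i$. There are finitely many such pairs up to simultaneous conjugation. For each of them, the commutators
$$[x^d,y^{e}],\qquad1\le d,e\le r,$$
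are non-trivial. Surface groups are residually free [Ba], hence residually finite $2$-groups. Choose a homomorphism $\rho$ from $\pi$ to a finite $2$-group that kills none of these commutators.

Suppose $X$ has been lifted to $X'$ on the cover with group $\pi'\subset\pi$, and that $\rho(\pi')$ is not cyclic. Then $\rho(\pi')$ surjects onto $(\mathbb Z/2)^2$. By Lemma 4.1 and the hypothesis, the stabiliser of $X'$ contains a subtorus of codimension at most one in $H^1(\pi';\Lambda^*)$. So it contains a subgroup of index at most two in $H^1(\pi';\pm1)$.

Hence $X'$ is fixed by a non-trivial quadratic character of $\rho(\pi')$. Lifting to the corresponding double cover halves the order of $\rho(\pi')$. After finitely many steps, $\rho(\pi')$ is cyclic.

Now $p_*(X'|_i)=X|_i$. So each geodesic occurring in $X'|_i$ covers one occurring in $X|_i$, with degree at most $r$. A crossing or self-crossing among these geodesics would give a pair $x^d,y^{e}\in\pi'$ as above. This is impossible, because $\rho(\pi')$ is abelian.

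So the geodesics in $X'|_i$ are simple, and any two are equal or disjoint. By (1) and Lemma 5.3(2), only one pair $(\gamma',\lambda')$ occurs, up to reversing orientation. Thus $X'|_i\in\operatorname{thick}(B(\gamma',\lambda',1))$. ∎

**Proof of Theorem B(1).** Let $X$ be essential and torus-like, and suppose $X=p_*X'$ for a double cover. The surjection $\kappa_X$ factors through the first summand of (5). So $X'$ is again essential and torus-like, and $\operatorname{Hom}^*(X',\tau X')=0$.

By Lemma 5.1, Proposition 5.4 applies. So at the top of some tower of double covers, the lift lies in the thick subcategory of a product torus.

This property descends one step at a time. Suppose $X'\in\operatorname{thick}(L')$. Then $\operatorname{thick}(X')=\operatorname{thick}(L')$ by Lemma 5.2, so $\operatorname{Hom}^*(L',\tau L')=0$. By (5), the push-forward of the relevant factor of $L'$ is spherical. By Theorem C, $L=p_*L'$ is a product torus, and $p_*X'\in\operatorname{thick}(L)$.

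Lemma 5.2 on $M$ now gives the result. The curves can be taken embedded, since a non-separating simple class has embedded representatives of every flux [AS, Lemma 2.10]. A shift is absorbed by reversing one orientation. ∎

**Proof of Theorem B(2).** For $n=1$ this follows from (1). Let $n=2$. For each lift, $\operatorname{End}^*(X')$ is a subalgebra of $\operatorname{End}^*(X)$, whose odd part injects into $\mathfrak m/\mathfrak m^2$. So the second paragraph of the proof of Lemma 5.1 verifies the hypothesis of Proposition 5.4. We obtain a lift $X'\in\operatorname{thick}(L')$.

If a curve of $L'$ separates, take a double cover that is non-trivial on both sides of it. The curve lifts to two disjoint, non-isotopic, non-separating curves. By (5), push-forward identifies $\operatorname{thick}(L')$ with the thick subcategory of a lift of $L'$. So we may assume that both curves $\gamma'_i$ are non-separating.

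By (1) and (3), $X'_z$ is orthogonal to $X'$ unless $z(\gamma'_1)=z(\gamma'_2)=1$. By Lemma 4.1, $\kappa_{X'}(H^1(M'))$ has dimension at least two, so it generates $\operatorname{End}^*(X)$. Thus $X'$ is essential and torus-like. By Lemma 5.2, $X'$ is $L'$ up to shift.

So $X=p_*X'$ is a product of two non-zero objects. Since $\dim\operatorname{End}^*(X)=4$, Theorem C shows that both are spherical. ∎

## 6. Proof of Theorem A

Let $\Phi:\mathcal C(M)\to\mathcal C(M')$ be an equivalence. Let $\Phi_*:H^*(M;\Lambda)\to H^*(M';\Lambda)$ be the induced isomorphism of Hochschild cohomology rings. A priori it preserves degree only modulo two.

### Step 1. The manifolds are symplectomorphic

Let $P\times P'$ act on the bimodule of $\Phi$ by $\Phi\mapsto u'\circ\Phi\circ u^{-1}$. By Lemma 4.1, the stabiliser $G$ has Lie algebra
$$\{(v,v'):\Phi_*\kappa(v)=\kappa'(v')\}.$$
Since $\kappa$ and $\kappa'$ are surjective, $G$ surjects onto both $P$ and $P'$. So $\Phi$ conjugates $\operatorname{Pic}(M)$ onto $\operatorname{Pic}(M')$.

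By the Jordan decomposition, $G\cap(T\times T')$ surjects onto $T$ and $T'$. The tori act faithfully, so this subgroup is the graph of an isomorphism $T\cong T'$. Its derivative is $\Phi_*|_{H^1}$. Therefore $\Phi_*$ maps $H^1(M;\mathbb Z)$ isomorphically onto $H^1(M';\mathbb Z)$.

By the Künneth formula, two independent classes in $H^1(M)$ can have zero product only if they lie in the same summand $H^1(\Sigma_i)$. Since $g_i\ge2$, every non-zero class in a summand has such a partner. So $\Phi_*$ matches the summands. After renumbering, $\Phi_*H^1(\Sigma_i;\mathbb Z)=H^1(\Sigma'_i;\mathbb Z)$, and the genera agree.

Let $o_i\in H^2(\Sigma_i;\mathbb Z)$ be the orientation class. Then $\Phi_*o_i=\pm o'_i$. By (F5), $\Phi_*$ sends $\sum\operatorname{area}(\Sigma_i)\,o_i$ to $\sum\operatorname{area}(\Sigma'_i)\,o'_i$. So all the signs are positive and the areas agree. By Moser's theorem, $\Sigma_i$ and $\Sigma'_i$ are symplectomorphic.

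From now on we take $M'=M$. Then $\Phi$ normalises each $T_i$, and $\Phi_*$ fixes each $o_i$.

### Step 2. Matching the curves

Let $\mathcal N_j$ be the set of unoriented non-separating simple classes in $\Sigma_j$. By Theorem B and (3), the $\operatorname{Pic}(M)$-orbits of essential torus-like objects are indexed by $\prod\mathcal N_j$. So $\Phi$ induces a bijection $\phi$ of this set.

Let $X$ and $Y$ be essential torus-like objects, with tuples $(\gamma_j)$ and $(\gamma'_j)$. We need two facts.

**(a)** The set $\{z\in T:\operatorname{Hom}^*(X,Y_z)\ne0\}$ is a product $\prod D_j$. Here $D_j=T_j$ if $\gamma_j$ and $\gamma'_j$ cross, $D_j$ is a hypersurface if they coincide, and $D_j$ is empty otherwise.

Indeed, the set depends only on $\operatorname{thick}(X)$ and $\operatorname{thick}(Y)$. By Lemma 5.2 we may replace $X$ and $Y$ by product tori, and then apply (1) and (3).

**(b)** If $\gamma_j$ and $\gamma'_j$ cross for all $j$, then $\dim\operatorname{Hom}^*(X,Y)=\prod_j i(\gamma_j,\gamma'_j)$.

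To see this, write $\hom(X,Y)=\hom(L,L'\otimes V)$, with $L,L'$ product tori and $\dim H^*(V)=1$. This complex is $\mathcal E\otimes^{\mathbb L}_{\Lambda[H]}V$, where $\mathcal E=\hom(L,L'\otimes\Lambda[H])$ is a perfect complex on $T$. By (1) and (3), the cohomology of every fibre of $\mathcal E$ has the stated dimension. So $\mathcal E$ is quasi-isomorphic to a graded vector bundle of that rank, and (b) follows.

By (a), if two tuples differ in just one entry, where their curves cross, then their images under $\phi$ differ in just that entry, and cross there. Any two classes in $\mathcal N_j$ are both crossed by a third. It follows that $\phi=\prod\phi_j$, where $\phi_j$ and its inverse preserve crossing. By (b), each $\phi_j$ also preserves intersection number one.

Fix a chain $\zeta_{j,1},\dots,\zeta_{j,2g_j}$ in each $\Sigma_j$. Then $\phi_j$ sends it to another chain. Any two such chains are related by an orientation-preserving diffeomorphism [FM, §1.3], hence by a symplectomorphism. After composing $\Phi$ with a product symplectomorphism, we may assume that $\phi_j$ fixes every $\zeta_{j,k}$.

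The classes $[\zeta_{j,k}]$ form a basis of $H$. Let $a_{j,k}$ be the dual basis. Since $\kappa_{\Phi X}\circ\Phi_*=\Phi\circ\kappa_X$, the map $\Phi_*$ preserves the annihilator of each $[\zeta_{j,k}]$ in $H^1(\Sigma_j)$. Hence $\Phi_*a_{j,k}=\pm a_{j,k}$.

Because $\Phi_*$ fixes $o_j$, it preserves the intersection form of $\Sigma_j$, so the sign depends only on $j$. Where it is negative, compose with the hyperelliptic involution that preserves each chain curve. We may now assume $\Phi_*=\mathrm{id}$. Elements of $\operatorname{Pic}(M)$ commute with $T$, so composing with them keeps this property.

### Step 3. Fixing the generators

For a multi-index $I=(i_1,\dots,i_n)$, put $L_I=\zeta_{1,i_1}\boxtimes\dots\boxtimes\zeta_{n,i_n}$. These objects split-generate $\mathcal C(M)$. By Step 2,
$$\Phi L_I\cong(L_I)_{u_I}[\varepsilon_I]\qquad\text{for some }u_I\in P,\ \varepsilon_I\in\mathbb Z/2.$$

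The group $P$ has one coordinate for each odd monomial in the $a_{j,k}$. It is multiplicative in degree one and additive in higher degrees. By (3) and Lemma 4.1, the object $(L_I)_u$ depends only on the coordinates of $u$ for monomials in $a_{1,i_1},\dots,a_{n,i_n}$. Choose $u_I$ with all other coordinates trivial.

Call $I$ and $I'$ *adjacent* if they differ in only one entry $j$, and there by one. Then $\operatorname{Hom}^*(L_I,L_{I'})$ has dimension $2^{n-1}$. Applying $\Phi$, so does $\operatorname{Hom}^*(L_I,(L_{I'})_u)$, where $u=u_{I'}u_I^{-1}$.

The coordinates of $u$ involving $a_{j,i_j}$ fix $L_{I'}$, and those involving $a_{j,i'_j}$ fix $L_I$. So we may discard both kinds. What remains is an element $(z,\alpha)$ involving only the common variables $a_{m,i_m}$ with $m\ne j$.

By the Künneth formula, the Hom space vanishes unless $z=1$. If $z=1$, it is, up to shift, the cohomology of the exterior algebra on these $n-1$ variables with differential $\alpha\wedge$. This has dimension $2^{n-1}$ only if $\alpha=0$. So $u_I$ and $u_{I'}$ agree on their common monomials.

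The multi-indices whose variables include those of a given monomial form a connected set under adjacency. Hence there is a single $u\in P$ with $(L_I)_u\cong(L_I)_{u_I}$ for all $I$. Compose $\Phi$ with $u^{-1}$.

Each non-zero space $\operatorname{Hom}^*(L_I,L_{I'})$ is a cyclic $H^*(M;\Lambda)$-module. It has a homogeneous generator $e_{II'}$, which is a tensor product of identities and intersection points. Since $\Phi$ is $H^*(M;\Lambda)$-linear on morphisms, comparing the parities of generators gives $\varepsilon_I=\varepsilon_{I'}$ for adjacent indices. After a shift, $\Phi L_I\cong L_I$ for all $I$.

### Step 4. The remaining functor lies in $P$

Let $\mathcal A$ be a minimal, strictly unital model of the full subcategory on the $L_I$. Represent $\Phi$ by a strictly unital $A_\infty$-automorphism of $\mathcal A$ that is the identity on objects. On each cyclic module $\operatorname{Hom}^*(L_I,L_{I'})$, its linear term is a scalar $c_{II'}$ times a unipotent map, and $c_{II}=1$.

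Whenever $e_{I'I''}e_{II'}\ne0$, we have $c_{II''}=c_{I'I''}c_{II'}$. This applies when $I''=I$, by (F2). It also applies when the two moves change different entries.

So $c$ is a $1$-cocycle on the cube complex of multi-indices, and all the $c_{II'}$ are determined by its values on edges. This complex is a product of intervals, so $c$ is a coboundary. After rescaling the isomorphisms $\Phi L_I\cong L_I$, the linear term of $\Phi$ is unipotent.

Now $\Phi$ is an automorphism of the bar coalgebra of $\mathcal A$. It is unipotent on each finite-dimensional piece of the length filtration. Therefore $\Phi_t=\exp(t\log\Phi)$ is polynomial in $t$ on each piece. It is a unital $A_\infty$-automorphism for all integers $t$, hence for all $t$. This gives an action of $\mathbb G_a$ in the sense of §4.3.

Let $\mathbb G_a\times P$ act on the identity bimodule, with one factor on each side. Since $\kappa$ maps $\operatorname{Lie}P$ onto $HH^{\mathrm{odd}}$, Lemma 4.1 shows that the stabiliser surjects onto $\mathbb G_a$. Taking $t=1$, we find that $\Phi$ is isomorphic to an element of $P$. This proves the first assertion of Theorem A.

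### Step 5. The group

Balanced symplectomorphisms give a homomorphism $\Gamma_g\to\operatorname{Auteq}\mathcal C(\Sigma)$ [AS, §2.6]. Identify symplectomorphic factors and give them the same balancing. Together with permutations of the tensor factors, this gives a homomorphism
$$(\Gamma_{g_1}\times\dots\times\Gamma_{g_n})\rtimes\mathfrak S\to\operatorname{Auteq}\mathcal C(M).$$
The symplectomorphisms used above may be chosen balanced. So the image of this homomorphism and the normal subgroup $\operatorname{Pic}(M)$ generate the whole group.

Suppose an element of the source maps into $\operatorname{Pic}(M)$. Then it acts trivially on $H^1(M)$, so its permutation is trivial. It also fixes every non-separating simple class in each factor. A mapping class with this property is trivial, or is the hyperelliptic involution in genus two [FM, §3.4]. The latter acts by $-1$ on $H^1$, so it is excluded. This gives the semidirect product in Theorem A. ∎
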